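\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cN{{\mathcal N}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\bx{{\mathbf x}}
\def\bl{{\mathbf l}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The number of Carmichael numbers with three prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are $O(x^{1/3}/(\log x)^3)$ Carmichael numbers up to $x$ with exactly three prime factors. This is the order of magnitude conjectured by Granville and Pomerance. We also show that their conjectured asymptotic formula follows from the Hardy--Littlewood conjecture for prime triples.
\end{abstract}

\maketitle

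\section{Introduction}

Counting Carmichael numbers is a classical problem. Recall that a composite number $N$ is Carmichael if $N\mid a^N-a$ for every integer $a$. Alford, Granville and Pomerance \cite{AGP} proved that there are infinitely many of them, and the conjecture of Erd\H os that there are $x^{1-o(1)}$ of them up to $x$ has recently been settled (see \cite{Gr}). They become much rarer once their shape is prescribed. For instance, Cilleruelo, Luca and Pizarro \cite{CLP} used Diophantine approximation to show that each sequence $\{2^nk+1\}_{n\ge1}$ contains only finitely many.

Here we prescribe the number of prime factors. This number is at least three, and we write $C_3(x)$ for the number of Carmichael numbers $N\le x$ with exactly three prime factors. Granville and Pomerance \cite{GP} conjectured that
\begin{equation}\label{eq:GP}
C_3(x)\sim\tau_3\frac{x^{1/3}}{(\log x)^3}
\end{equation}
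with an explicit constant $\tau_3>0$, which is shown at \eqref{eq:tau} below. The bound $C_3(x)\le x^{\theta+o(1)}$ was obtained with $\theta=1/2$ by Damg\aa rd, Landrock and Pomerance \cite{DLP}, with $\theta=5/14$ by Balasubramanian and Nagaraj \cite{BN}, and with $\theta=7/20$ by Heath-Brown \cite{HB07} in 2007. As far as we know, the last bound has not been improved since. We prove an upper bound of the conjectured order.

\begin{theorem}\label{thm:1}
As $x\to\infty$, we have
$$
C_3(x)\le(48\tau_3+o(1))\frac{x^{1/3}}{(\log x)^3}.
$$
If the Hardy--Littlewood conjecture holds for every fixed triple of linear polynomials, then \eqref{eq:GP} holds.
\end{theorem}

The first assertion is unconditional, and $48$ is the usual factor lost by Selberg's sieve for prime triples. No uniformity in the coefficients is assumed in the second assertion. We obtain no unconditional lower bound, and it remains unknown whether $C_3(x)\to\infty$.

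Theorem \ref{thm:1} comes from a statement in which primes play no role. We say that integers $1<n_1<n_2<n_3$ form a \emph{Korselt triple} if each $n_i-1$ divides $n_1n_2n_3-1$. Write
$$
(n_1,n_2,n_3)=(ga+1,\,gb+1,\,gc+1),\qquad \gcd(a,b,c)=1.
$$
As in \cite{GP}, the triple is called \emph{primitive} if $g\le abc$. The other triples lie in the linear families of Chernick \cite{Ch}, such as $(6y+1,12y+1,18y+1)$, and are easy to count. Let $\cT$ be the set of triples of pairwise coprime integers $1\le a<b<c$.

\begin{theorem}\label{thm:2}
There is an absolute constant $\delta>0$ such that the number of primitive Korselt triples with $n_1n_2n_3\le x$ is $O(x^{1/3-\delta})$. The number of all Korselt triples with $n_1n_2n_3\le x$ is
$$
x^{1/3}\sum_{(a,b,c)\in\cT}(abc)^{-4/3}+O(x^{1/3-\delta}).
$$
\end{theorem}

To prove Theorem \ref{thm:2}, we place $(a,b,c)$ on a rational plane of small height. On such a plane, Korselt's condition produces a rational point of $\PP^1\times\PP^1$ which is very close to one curve and lies on another curve modulo a large integer. We count these points by the determinant method of Bombieri and Pila \cite{BP}, in the form that Heath-Brown \cite{HB12} gave it for points near a curve. Slicing by planes and the $p$-adic determinant estimate in Lemma \ref{lem:high} are also ideas of Heath-Brown (see \cite{HB02}). Our use of normed lattices of forms is in the spirit of Chen \cite{Chen}, and the comparison of auxiliary curves at successive scales is in the spirit of Salberger \cite{Sal}.

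Section 2 contains elementary estimates, and Sections 3 and 4 give the two results on curves that we need. We then deduce Theorem \ref{thm:1} from Theorem \ref{thm:2}, and finally prove Theorem \ref{thm:2}. Throughout, $\eps$ is a small positive number on which implied constants may depend. We write $\omega(m)$ for the number of distinct primes dividing $m\ne0$, and $\rad(m)$ for their product.

\section{Preliminary considerations}

By Korselt's criterion, a composite number $N$ is Carmichael precisely when it is squarefree and $p-1\mid N-1$ for each prime $p\mid N$. So $C_3(x)$ counts the Korselt triples of primes with product at most $x$. Put
$$
e_1=a+b+c,\qquad e_2=ab+bc+ca,\qquad e_3=abc.
$$
Since $n_1n_2n_3-1=g(g^2e_3+ge_2+e_1)$, we have a Korselt triple if and only if each of $a,b,c$ divides $ge_2+e_1$. A prime dividing two of $a,b,c$ then divides the third, so $(a,b,c)\in\cT$. Thus Korselt triples correspond to the solutions of
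\begin{equation}\label{eq:main}
he_3=ge_2+e_1,\qquad (a,b,c)\in\cT,\quad g,h\ge1.
\end{equation}
As $\gcd(e_2,e_3)=1$, the possible values of $g$ for a given $(a,b,c)\in\cT$ are
\begin{equation}\label{eq:family}
g=g_0+e_3y\qquad(y=0,1,2,\ldots),
\end{equation}
for a certain $g_0\in[1,e_3]$. The primitive triple is the one with $y=0$.

\begin{lemma}\label{lem:imp}
For $(a,b,c)\in\cT$, the number of $y\ge1$ with $n_1n_2n_3\le x$ is at most $x^{1/3}e_3^{-4/3}$, and differs from this quantity by $O(1)$. Moreover,
$$
\sum_{(a,b,c)\in\cT,\ e_3>x^{1/8}}x^{1/3}e_3^{-4/3}\ll x^{3/10}.
$$
\end{lemma}

\begin{proof}
The first assertion follows from $g^3e_3<n_1n_2n_3\le(g+1)^3e_3$. The second holds because each value of $e_3$ arises from $O(e_3^\eps)$ triples, and $7/24<3/10$.
\end{proof}

To count primitive triples, we split the solutions of \eqref{eq:main} into \emph{boxes}
$$
A\le a<2A,\quad B\le b<2B,\quad C\le c<2C,\quad G\le g<2G,
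$$
where $A\le B\le C$ and $G\le8ABC$ are powers of $2$. We put
$$
M=ABC,\qquad X=G^3M,\qquad H=G/A,
$$
and let $\cN$ be the number of solutions in the box. Observe that $X<n_1n_2n_3$, and that $h\asymp H$ because $g/a<h\le(3g+3)/a$. The next lemma uses divisor arguments of the kind found in \cite{BN,HB07}; for the identities, see also \cite{Chick}.

\begin{lemma}\label{lem:elem}
We have
$$
\cN\ll X^\eps\min\{M,\ GB,\ G^2A/B,\ GA^2\}.
$$
For $U>0$, the number of solutions in the box with $\gcd(a,b+c)\ge U$ is $O(X^\eps G(AC)^{2/3}/U)$.
\end{lemma}

\begin{proof}
The bound $\cN\ll M$ follows from \eqref{eq:family}. Put $s=b+c$ and $j=ha-g$. Equation \eqref{eq:main} becomes $jbc=n_1s+a$, so $j$ is a positive integer with $j\asymp GA/B$. It also gives
\begin{align}
(jb-n_1)e_2&=ha^2b^2+a^2+ab+b^2,\label{eq:i1}\\
(jb-n_1)(jc-n_1)&=n_1^2+aj,\label{eq:i2}\\
(jb-n_1)s&=jb^2+a,\label{eq:i3}\\
je_2&=(ha^2+1)s+a.\label{eq:i4}
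\end{align}
By the divisor bound, these four identities show that a solution is determined in $O(X^\eps)$ ways by $(a,b,h)$, by $(a,h,j)$, by $(a,b,j)$, and by $(a,s,h)$, respectively. The first three of these facts give the remaining bounds for $\cN$.

There are $O(AC/U)$ pairs $(a,s)$ with $\gcd(a,s)\ge U$, so \eqref{eq:i4} bounds the number of such solutions by $O(X^\eps GC/U)$. Further, $\gcd(a,s)$ divides $j$ by \eqref{eq:i3}. Hence $\gcd(a,j)\ge U$, and counting triples $(a,b,j)$ gives the bound $O(X^\eps GA^2/U)$. We take the geometric mean of the two bounds with weights $2/3$ and $1/3$.
\end{proof}

\section{Thue equations}

\begin{theorem}[Bombieri and Schmidt, \cite{BS}]\label{thm:BS}
Let $T\in\Z[u,v]$ be a form of degree $r\ge3$ which is irreducible over $\Q$, and let $f$ be a nonzero integer. Then $T(u,v)=f$ has $O(r^{1+\omega(f)})$ solutions in coprime integers, with an absolute implied constant.
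\end{theorem}

We use it through the following standard consequence.

\begin{lemma}\label{lem:thue}
Let $T\in\Z[u,v]$ be a nonzero form of bounded degree with two nonproportional linear factors over $\C$. Assume that its coefficients and the integer $f\ne0$ have size at most $X^{O(1)}$. Then $T(u,v)=f$ has $O(X^\eps)$ solutions in coprime integers of size at most $X^{O(1)}$.
\end{lemma}

\begin{proof}
Each irreducible factor of $T$ in $\Z[u,v]$ takes a value dividing $f$, and by the divisor bound we may fix these values. If all the factors are linear, then $(u,v)$ is determined. If one has degree at least $3$, we apply Theorem \ref{thm:BS}. If one is quadratic, then completing the square gives an integer of prescribed norm in a quadratic field. The number of ideals of that norm is at most its number of divisors, and each ideal has $O(\log X)$ generators whose conjugates have size at most $X^{O(1)}$.
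\end{proof}

\section{Integer points on curves}

We also need the following bound, which is uniform in the curve.

\begin{theorem}[Pila, \cite{Pila}]\label{thm:Pila}
An absolutely irreducible curve of degree $r$ in affine $s$-space contains $O_{r,s,\eps}(V^{1/r+\eps})$ integer points in the cube $[-V,V]^s$, for all $V\ge1$.
\end{theorem}

\section{Proof of Theorem \ref{thm:1}}

Here we take Theorem \ref{thm:2} for granted. For $(a,b,c)\in\cT$, formula \eqref{eq:family} makes $n_1,n_2,n_3$ linear polynomials in $y$. Let $\rho(p)$ be the number of roots of their product modulo the prime $p$, and put
\begin{equation}\label{eq:tau}
\mathfrak S(a,b,c)=\prod_p\frac{1-\rho(p)/p}{(1-1/p)^3},\qquad
\tau_3=27\sum_{(a,b,c)\in\cT}\frac{\mathfrak S(a,b,c)}{(abc)^{4/3}}.
\end{equation}
We have $\rho(p)=3$ unless $p\mid abc(b-a)(c-a)(c-b)$. Hence $\mathfrak S(a,b,c)\ll e_3^\eps$, and the series converges.

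Let $\pi_{a,b,c}(Y)$ count the integers $1\le y\le Y$ for which $n_1,n_2,n_3$ are all prime. By Theorem \ref{thm:2} and Lemma \ref{lem:imp},
\begin{equation}\label{eq:C3}
C_3(x)=\sum_{(a,b,c)\in\cT,\ e_3\le x^{1/8}}\pi_{a,b,c}(x^{1/3}e_3^{-4/3})+O(x^{1/3-\delta}+x^{3/10}).
\end{equation}
We treat the sum as in \cite{GP}. The upper bound sieve gives $\pi_{a,b,c}(Y)\ll e_3^\eps Y/(\log Y)^3$, uniformly in the triple and in $Y\ge2$. For a fixed triple, it gives
$$
\pi_{a,b,c}(Y)\le(48\,\mathfrak S(a,b,c)+o(1))\frac{Y}{(\log Y)^3}
$$
(see Chapters 2 and 5 of \cite{HR}). The Hardy--Littlewood conjecture asserts that equality holds here with $1$ in place of $48$.

All the arguments $x^{1/3}e_3^{-4/3}$ in \eqref{eq:C3} are at least $x^{1/6}$. So, after division by $x^{1/3}/(\log x)^3$, the term indexed by $(a,b,c)$ is $O(e_3^{-4/3+\eps})$ uniformly in $x$. Its upper limit as $x\to\infty$ is at most $48\cdot27\,\mathfrak S(a,b,c)e_3^{-4/3}$. Under the Hardy--Littlewood conjecture, it tends to $27\,\mathfrak S(a,b,c)e_3^{-4/3}$. Both assertions of the theorem follow by dominated convergence.

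\section{The proof of Theorem \ref{thm:2}}

By Lemma \ref{lem:imp}, the second assertion follows from the first, where we may assume that $\delta\le1/30$. Since there are $O((\log x)^4)$ boxes with $X\le x$, it is enough to show that
\begin{equation}\label{eq:goal}
\cN\ll X^{1/3-\delta}
\end{equation}
for all boxes, with some absolute $\delta>0$.

In Sections \ref{s:plane}--\ref{s:count} we fix a box in which $X$ is large in terms of $\eps$ and
$$
Q:=GA\ge X^{1/4}.
$$
We also fix a primitive vector $\bl=(l_1,l_2,l_3)\in\Z^3$ such that
$$
l_1l_2l_3\ne0,\qquad L:=\max\{|l_1|A,|l_2|B,|l_3|C\}\le X.
$$
In those sections, a \emph{solution} is a solution of \eqref{eq:main} in the box for which $\bx=(a,b,c)$ lies on the plane $\bl\cdot\bx=0$. We assume that there is at least one.

\subsection{The equation on a plane}\label{s:plane}

Since $a,b,c>0$, the $l_i$ are not all equal. Write
$$
\bl\times(1,1,1)=(l_2-l_3,\,l_3-l_1,\,l_1-l_2)=d\bx_0,
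$$
where $d\ge1$ and $\bx_0=(a_0,b_0,c_0)$ is a primitive integer vector. Then $\bx_0$ lies on the plane and $a_0+b_0+c_0=0$. Put
$$
R=-e_2(\bx_0)=a_0^2-b_0c_0=(a_0^2+b_0^2+c_0^2)/2.
$$
A prime dividing $R$ and one of $a_0,b_0,c_0$ would divide all three. Therefore
\begin{equation}\label{eq:R}
\gcd(R,a_0b_0c_0)=1,\qquad d|a_0|\ll L/B,\qquad d\sqrt R\ll L/A.
\end{equation}
Complete $\bx_0$ to a basis $\bx_1,\bx_0$ of the lattice of integer points of the plane, with $|\bx_1|\le X^{O(1)}$, and write $\bx=u\bx_1+v\bx_0$. From now on, we regard $a,b,c,e_1,e_2,e_3$ as forms in $\Z[u,v]$. We have $\bx_1\times\bx_0=\pm\bl$ and $(\bx_1\times\bx_0)\times(1,1,1)=e_1(\bx_1)\bx_0$. So we may choose the sign of $\bx_1$ in such a way that $e_1=du$.

The cubic form $Re_3+b_0c_0ae_2$ vanishes at $\bx_0$. Hence there is a quadratic form $q\in\Z[u,v]$ with
\begin{equation}\label{eq:q}
uq=Re_3+b_0c_0ae_2=a_0^2ae_2-Ra^2(b+c).
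\end{equation}
We introduce a new variable $k$ and the polynomials
$$
\Gamma=uk-b_0c_0ah,\qquad\Theta=hq-ke_2
$$
in $\Z[u,v,h,k]$. By \eqref{eq:q}, they satisfy the identity
\begin{equation}\label{eq:id}
Rhe_3=\Gamma e_2+u\Theta.
\end{equation}

\begin{lemma}\label{lem:k}
For every solution there is an integer $k$ such that
\begin{equation}\label{eq:two}
\Gamma(u,v,h,k)=Rg\qquad\text{and}\qquad\Theta(u,v,h,k)=Rd.
\end{equation}
Different solutions give different points $((u:v),(h:k))$ of $\PP^1\times\PP^1$.
\end{lemma}

\begin{proof}
We have $u>0$ and $\gcd(u,v)=1$. Reducing \eqref{eq:main} modulo $u$ gives $hv^3a_0b_0c_0\equiv-gRv^2$. Since $a\equiv va_0\pmod u$, the number $k=(Rg+b_0c_0ah)/u$ is an integer. This is the first equation, and the second follows on comparing \eqref{eq:id} with \eqref{eq:main}. The ratio $(u:v)$ determines $(u,v)$, and then $(h:k)$ determines $(h,k)$ by the second equation.
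\end{proof}

We identify a solution with the vector $(u,v,h,k)$, which has size at most $X^{O(1)}$. By \eqref{eq:two}, it lies on the curve $\Gamma=0$ modulo $R$. We next show that it is close to the curve $\Theta=0$.

Among the linear forms $a/A$, $b/B$, $c/C$, discard one whose index attains the maximum defining $L$, and call the other two $y_0,y_1$. They are real coordinates on the plane, and the discarded form is a linear combination of them with coefficients in $[-1,1]$. Since $\bx_1\times\bx_0=\pm\bl$, the linear map $(y_0,y_1)\mapsto(u,v)$ has determinant $\pm M/L$. Let $\bx(t)$ be the point with $(y_0,y_1)=(1,t)$, and put
$$
E(t)=\frac{e_2(\bx(t))}{BC},\qquad F(t)=\frac{q(\bx(t))}{AL\sqrt R},\qquad K=\frac{AL\sqrt R}{BC}.
$$
The \emph{parameter} of a solution is $t=y_1/y_0\in(1/2,2)$.

The coordinates of $\bx(t)$ are polynomials in $t$ of degree at most $1$, with coefficients $O(A)$, $O(B)$ and $O(C)$, respectively. So $E$ has bounded coefficients. The same is true of $F$. Indeed, on an interval of length $\gg1$ around the parameter of a solution, the three coordinates are positive and of orders $A,B,C$. There $u\asymp C/d$, and \eqref{eq:q} and \eqref{eq:R} give
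$$
|q(\bx(t))|\ll da_0^2AB+dRA^2\ll AL\sqrt R.
$$
For a solution with parameter $t$, we have $E(t)\asymp1$ and $k=hq/e_2-Rd/e_2$. Here $Rd/e_2\ll K/A^2=HK/Q$ by \eqref{eq:R}. Thus
\begin{equation}\label{eq:near}
\bx=y_0\bx(t),\qquad (h,k)=\lambda\bigl(HE(t),\,HK(F(t)+z)\bigr),
\end{equation}
with $y_0\asymp1$, $\lambda\asymp1$ and $z\ll1/Q$.

\subsection{A lattice of auxiliary forms}

A \emph{form of bidegree $(n,m)$} is a polynomial which is homogeneous of degree $n$ in $(u,v)$ and of degree $m$ in $(h,k)$. Consider the ring
$$
\cO=\Z[u,v,h,k,\Gamma/R]\subset\Q[u,v,h,k].
$$
Its elements take integer values at all solutions. Its elements of bidegree $(n,m)$ make up a lattice $\cO_{n,m}$ in the space of real forms of that bidegree.

\begin{lemma}\label{lem:gauss}
Let $\Phi$ be a primitive vector of one of the lattices $\cO_{n,m}$. If $\Psi\in\Q[u,v,h,k]$ and $\Phi\Psi\in\cO$, then $\Psi\in\cO$.
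\end{lemma}

\begin{proof}
By Gauss's lemma, $\cO\cong\Z[u,v,h,k,g]/(\Gamma-Rg)$. The polynomial $\Gamma-Rg$ is linear in $k$ with leading coefficient $u$. At $u=0$ it becomes $-a_0b_0c_0vh-Rg$, which is nonzero modulo every prime $p$ by \eqref{eq:R}. So $\Gamma-Rg$ is irreducible modulo $p$, and $\cO/p\cO$ is a domain. Let $f\ge1$ be the least integer with $f\Psi\in\cO$. If a prime $p$ divided $f$, then $\Phi$ and $f\Psi$ would be nonzero elements of $\cO/p\cO$ with product zero. Hence $f=1$.
\end{proof}

A \emph{dyadic interval} is an interval $I=[t_0,t_0+|I|)\subset[0,2)$ with $|I|\in\{1,1/2,1/4,\ldots\}$ and $t_0/|I|\in\Z$. A solution is \emph{in $I$} if its parameter is. For a real form $\Phi$, put
$$
\widetilde\Phi(t,z)=\Phi\bigl(u(\bx(t)),\,v(\bx(t)),\,HE(t),\,HK(F(t)+z)\bigr),
$$
and let $\|\Phi\|_I$ be the Euclidean length of the vector of coefficients of the polynomial $\widetilde\Phi(t_0+|I|t,z/Q)$. In each bidegree the map $\Phi\mapsto\widetilde\Phi$ is injective, so this is a Euclidean norm. For forms of bounded bidegree, we have
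\begin{equation}\label{eq:norm}
|\Phi(P)|\ll\|\Phi\|_I\ \text{ for all solutions $P$ in $I$},\qquad
\|\Phi\Psi\|_I\asymp\|\Phi\|_I\|\Psi\|_I.
\end{equation}
The first estimate follows from \eqref{eq:near}. The second holds because $\Phi\mapsto\widetilde\Phi$ is multiplicative, and the length of real polynomials of bounded degree is multiplicative up to constants.

We now fix
$$
n=10D,\qquad m=9D,\qquad r=(n+1)(m+1),
$$
where $D$ is an odd integer, large in terms of $\eps$. Define
\begin{equation}\label{eq:WZ}
W=X^{2\eps}M^{1/2}\left(\frac{H^2A}{BC}\right)^{9/20}A^{-1/20}R^{-23/200},\qquad
Z=\exp\left(\frac{5(\log W)^2}{4\log Q}\right).
\end{equation}
Since $Q\ge X^{1/4}$, we have $1\le Z\le X^{O(1)}$ with an absolute exponent.

\begin{lemma}\label{lem:covol}
Let $I$ be a dyadic interval with $|I|\ge1/Z$, and write the covolume of $\cO_{n,m}$ for the norm $\|\cdot\|_I$ as $\Delta(I)^{nr}$. Then
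$$
\Delta(I)\ll X^{-\eps}Z|I|.
$$
\end{lemma}

\begin{proof}
In each monomial $u^iv^{n-i}h^{m-j}k^j$, replace the factor $(uk)^{\min\{i,j\}}$ by $(\Gamma/R)^{\min\{i,j\}}$. The resulting forms lie in $\cO_{n,m}$. This change of basis is triangular with respect to the degree in $k$, and has determinant $R^{-\gamma}$, where
$$
\gamma=\sum_{i=0}^n\sum_{j=0}^m\min\{i,j\}=r\left(\frac m2-\frac{m^2}{6n}+O(1)\right)=nr\left(\frac{63}{200}+O(1/D)\right).
$$
Next, express the monomials in terms of the real basis
\begin{equation}\label{eq:basis}
y_0^{n-i}y_1^i(h/H)^{m-j}\bigl(k/(HK)\bigr)^j\qquad(0\le i\le n,\ 0\le j\le m).
\end{equation}
The determinant of this change of basis is $\pm(M/L)^{nr/2}(H^2K)^{mr/2}$. So, if $V$ is the volume of the parallelepiped spanned by the forms \eqref{eq:basis}, then
$$
\Delta(I)\le X^{O(1/D)}(M/L)^{1/2}(H^2K)^{9/20}R^{-63/200}V^{1/(nr)}.
$$
On inserting the value of $K$, the exponent of $L$ becomes $-1/20$. As $L\gg A\sqrt R$, we get
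\begin{equation}\label{eq:D1}
\Delta(I)\ll X^{-2\eps+O(1/D)}\,WV^{1/(nr)}.
\end{equation}

The map $\Phi\mapsto\widetilde\Phi$ sends the forms \eqref{eq:basis} to $t^iE(t)^{m-j}(F(t)+z)^j$. When we expand these in the monomials $(t-t_0)^iz^j$, we obtain a matrix of bounded size with bounded entries. By the Cauchy--Binet formula,
\begin{equation}\label{eq:V}
V\ll\prod_{(i,j)\in\cS}|I|^iQ^{-j}
\end{equation}
for some set $\cS$ of $r$ pairs of nonnegative integers which indexes a nonzero minor. Put
$$
\sigma=\frac1{nr}\sum_{(i,j)\in\cS}\left(i+\frac12\right),\qquad
\theta=\frac1{nr}\sum_{(i,j)\in\cS}\left(j+\frac12\right).
$$
We claim that
\begin{equation}\label{eq:st}
\sigma\theta\ge1/5\qquad\text{and}\qquad\theta\ge1/5.
\end{equation}

The unit squares with lower left corners in $\cS$ form a region of area $r$ in the positive quadrant. For any $\kappa>0$, the mean of $\kappa\xi_1+\xi_2/\kappa$ over such a region is at least its mean over the triangle $\kappa\xi_1+\xi_2/\kappa\le\sqrt{2r}$, which has the same area. Thus $n(\kappa\sigma+\theta/\kappa)\ge(2/3)\sqrt{2r}$. Taking $\kappa=\sqrt{\theta/\sigma}$ gives $\sigma\theta\ge2r/(9n^2)\ge1/5$.

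For the second inequality, note that $\Theta$ has bidegree $(2,1)$ and that $z\mid\widetilde\Theta$. For $1\le f\le n/2$, the multiples of $\Theta^f$ of bidegree $(n,m)$ form a space of dimension $(n-2f+1)(m-f+1)$, and their images are divisible by $z^f$. Since the minor is nonzero, $\cS$ must contain at least this many pairs with $j\ge f$. Summing over $f$, we find that
$$
\theta\ge\frac{10}9\int_0^{1/2}(1-2\xi)\left(\frac9{10}-\xi\right)d\xi+O(1/D)=\frac{11}{54}+O(1/D).
$$
This exceeds $1/5$ for large $D$, and \eqref{eq:st} follows.

By \eqref{eq:D1} and \eqref{eq:V}, we have $\Delta(I)\ll X^{-\eps}W|I|^\sigma Q^{-\theta}$ once $D$ is large. It remains to check that $W\xi^\sigma Q^{-\theta}\le Z\xi$ for $1/Z\le\xi\le1$. The logarithms of both sides are affine in $\log\xi$, so the two endpoints suffice. There the inequality reads
$$
\log W\le\sigma\log Z+\theta\log Q\qquad\text{and}\qquad\log W\le\log Z+\theta\log Q.
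$$
By \eqref{eq:st} and the inequality of arithmetic and geometric means, both right-hand sides are at least $2\sqrt{(\log Z)(\log Q)/5}=|\log W|$.
\end{proof}

Lemma \ref{lem:covol} will put the solutions on $O(Z)$ curves. We call a form \emph{admissible} if it is irreducible over $\Q$, has integer coefficients of size at most $X^{O(1)}$, and has bidegree $(n',m')$ with $n'\le n$ and $m'\le m$. Here the exponent $O(1)$ may depend on $\eps$. If $m'=0$, such a form vanishes at $O(1)$ solutions, because it leaves $O(1)$ choices for $(a,b,c)$, and $G\le8M$. We treat the cases $m'=1$ and $m'\ge2$ in turn.

\subsection{The case $m'=1$}

\begin{lemma}\label{lem:one}
Let $\Phi$ be admissible with $m'=1$. The number of solutions in a dyadic interval $I$ at which $\Phi$ vanishes is
$$
\ll X^\eps\left(1+\frac A{\rad(l_2l_3)}+\frac{|I|B}{\rad(l_1l_3)}\right).
$$
\end{lemma}

\begin{proof}
Write $\Phi=kP_0(u,v)-hP_1(u,v)$. Since $\Phi$ is irreducible and $\gcd(u,v)=1$, the number $\gcd(P_0(u,v),P_1(u,v))$ divides a fixed nonzero integer of size at most $X^{O(1)}$. This integer is the resultant of $P_0$ and $P_1$ if $n'\ge1$, and the assertion is trivial if $n'=0$. Also, $\gcd(h,k)\mid Rd$ by \eqref{eq:two}. Hence
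\begin{equation}\label{eq:sec}
(h,k)=\lambda\bigl(P_0(u,v),P_1(u,v)\bigr),
\end{equation}
where the nonzero rational number $\lambda$ takes $O(X^{\eps/2})$ values. Fix $\lambda$ and put $T=P_0q-P_1e_2$. Then $T(u,v)=Rd/\lambda\ne0$. By Lemma \ref{lem:thue}, we are done unless $T$ is a constant times a power of a linear form.

In that case, the vectors $\bx$ lie on at most two rational affine lines which miss the origin. Fix one such line. Along it, define $h,k$ by \eqref{eq:sec} and put $g=\Gamma/R$. Then $a,b,c,g,h$ are polynomial functions on the line, of degree at most $n+1$ and with rational coefficients. Since $\Theta=Rd$ on the line, \eqref{eq:id} shows that $he_3=ge_2+e_1$ holds identically.

Assume first that $a$ is not constant on the line, and use $a$ as the variable. We claim that, for every prime $p\mid l_2l_3$, the values of $a$ at the solutions occupy at most $n+1$ classes modulo $p$. If $p$ divides both $l_2$ and $l_3$, then $p\mid a$ and the claim is clear. Suppose that $p$ divides just one of them and that $n+2$ classes occur. By Lagrange interpolation, $b,c,g$ are polynomials in $a$ with $p$-integral coefficients. Their values $b^*,c^*,g^*$ at $a=0$ are then $p$-integral and satisfy
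$$
g^*b^*c^*+b^*+c^*=0,\qquad l_2b^*+l_3c^*=0.
$$
As the line misses the origin, $b^*$ and $c^*$ are nonzero. Both $b^*/c^*=-1-g^*b^*$ and $c^*/b^*=-1-g^*c^*$ are $p$-integral. So $l_2/l_3$ is a $p$-adic unit, a contradiction which proves the claim. It follows that $a$ lies in at most $(n+1)^{\omega(l_2l_3)}\ll X^{\eps/2}$ classes modulo $\rad(l_2l_3)$. Thus the line contains $O(X^{\eps/2}(1+A/\rad(l_2l_3)))$ solutions.

If $a$ is constant on the line, then $b$ is not, because $l_3\ne0$. The same argument puts $b$ in $O(X^{\eps/2})$ classes modulo $\rad(l_1l_3)$. The values of $b/a$ at two solutions in $I$ differ by $O(|I|B/A)$. So $b$ is confined to an interval of length $O(|I|B)$, and the lemma follows.
\end{proof}

\subsection{The case $m'\ge2$}

\begin{lemma}\label{lem:high}
Let $\Phi$ be admissible with $m'\ge2$.
\begin{itemize}
\item[(1)] The form $\Phi$ vanishes at $O(X^\eps(HB^2)^{1/5})$ solutions.
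\item[(2)] Let $I$ be a dyadic interval with $|I|\ge1/Z$. If $\Phi$ is nonzero at some solution in $I$, then it vanishes at $O(X^\eps Z|I|)$ solutions in $I$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\Phi$ is reducible over $\C$, then its rational zeros lie on two distinct conjugate curves, and there are $O(1)$ of them by B\'ezout's theorem. So we assume that $\Phi$ is absolutely irreducible. In particular, $n'\ge1$.

(1) The six forms
$$
\Theta,\quad a\Gamma,\quad b\Gamma,\quad a^2h,\quad abh,\quad b^2h
$$
are a basis of the forms of bidegree $(2,1)$. To see this, substitute $(h,k)=(e_2,q)$, which sends $\Theta$ to $0$ and $\Gamma$ to $Re_3$. A linear relation then gives $f_1e_3=f_2e_2$, with $f_1$ linear and $f_2$ quadratic in the independent forms $a,b$. The binary forms $e_2$ and $e_3$ are coprime, because our plane contains no coordinate axis. So $f_1=f_2=0$, and the relation is trivial.

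These six forms therefore embed $\PP^1\times\PP^1$ in $\PP^5$, and the image of $\Phi=0$ is an irreducible curve of degree $2m'+n'\ge5$. We pass to the affine chart $\Theta\ne0$ and rescale the coordinates. By Lemma \ref{lem:k}, the solutions give distinct integer points $(ag,bg,a^2h,abh,b^2h)$ on an affine curve of this degree. Their coordinates are $O(HB^2)$, so Theorem \ref{thm:Pila} applies.

(2) By B\'ezout's theorem, we may discard the $O(1)$ solutions at which both $\Phi$ and $\partial\Phi/\partial k$ vanish. At any other solution on $\Phi=0$, the integer $Ruh\,\partial\Phi/\partial k$ is nonzero and of size at most $X^{O(1)}$. It has $O(1)$ prime factors exceeding $X^\eps$. Hence there is a set of $O(1)$ primes
$$
X^\eps Z|I|<p\le2X^\eps Z|I|
$$
such that, at each of these solutions, one of the primes does not divide that integer. Fix such a prime $p$, and sort the corresponding solutions in $I$ into classes according to $(v/u,k/h)$ modulo $p$. There are at most $mp$ classes. It suffices to prove that each class has at most $2nm$ members.

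Suppose that some class has more. By B\'ezout's theorem, any form of bidegree at most $(n,m)$ which vanishes on the class is divisible by $\Phi$. Let $\Phi_1$ be a rational multiple of $\Phi$ which is primitive in $\cO_{n',m'}$. It takes a nonzero integer value at some solution in $I$, so \eqref{eq:norm} gives
\begin{equation}\label{eq:big}
\|\Phi_1\|_I\gg1.
\end{equation}
For $i\ge0$, let $\cL_i$ be the lattice of those elements of $\cO_{n,m}$ which are divisible by $\Phi^i$ in $\Q[u,v,h,k]$. Let $V_i$ be its covolume in its real span, with $V_i=1$ if $\cL_i=0$. Let $r_i$ be the rank of the free group $\cL_i/\cL_{i+1}$. We show that
\begin{equation}\label{eq:piece}
p^{r_i(r_i-1)/2}\ll V_i/V_{i+1}.
\end{equation}

We may assume that $r_i>0$. Choose a basis $\Phi_1^i\Psi_1,\ldots,\Phi_1^i\Psi_{r_i}$ of $\cL_i$ modulo $\cL_{i+1}$. The forms $\Psi_j$ lie in $\cO$ by Lemma \ref{lem:gauss}, and they are linearly independent modulo $\Phi$. So there are solutions $P_1,\ldots,P_{r_i}$ in our class for which $J=\det(\Psi_j(P_s))$ is a nonzero integer.

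Let $\xi_0$ be an integer representing the common residue of $v/u$ on the class. By Hensel's lemma, $k/h$ is given on the class by a power series in $\xi=v/u-\xi_0\in p\Z_p$ with coefficients in $\Z_p$. Since $p\nmid Ruh$, the same is true of $\Psi_j(1,v/u,1,k/h)$, and this differs from $\Psi_j(u,v,h,k)$ by a unit which does not depend on $j$. When the determinant is expanded, only terms involving $r_i$ distinct powers of $\xi$ survive. Hence $p^{r_i(r_i-1)/2}\mid J$.

On the other hand, $J$ is unchanged if we add to $\Psi_j$ a real multiple of $\Phi$ of the same bidegree, or a real linear combination of $\Psi_1,\ldots,\Psi_{j-1}$. By the Gram--Schmidt process, we can thus replace the $\Psi_j$ by real forms $\Psi_j^*$ such that the vectors $\Phi_1^i\Psi_j^*$ are orthogonal to each other and to $\cL_{i+1}$. By \eqref{eq:norm} and \eqref{eq:big},
$$
|J|\ll\prod_j\|\Psi_j^*\|_I\ll\prod_j\|\Phi_1^i\Psi_j^*\|_I=V_i/V_{i+1}.
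$$
This proves \eqref{eq:piece}.

Since $m'\ge2$ and $m$ is odd, at most $(m+1)/2$ of the $r_i$ are nonzero. Their sum is $r$, so the Cauchy--Schwarz inequality gives
$$
\sum_i\frac{r_i(r_i-1)}2\ge\frac{r^2}{m+1}-\frac r2\ge nr.
$$
Multiplying the inequalities \eqref{eq:piece}, we get $p^{nr}\ll V_0=\Delta(I)^{nr}$. By Lemma \ref{lem:covol}, $p\ll X^{-\eps}Z|I|$, which contradicts the choice of $p$ for large $X$.
\end{proof}

\subsection{The number of solutions on a plane}\label{s:count}

\begin{lemma}\label{lem:plane}
With $Z$ as in \eqref{eq:WZ}, the number of solutions on the plane $\bl\cdot\bx=0$ is
\begin{equation}\label{eq:plane}
\ll X^\eps\left(Z\left(1+\frac A{\rad(l_2l_3)}\right)+\frac B{\rad(l_1l_3)}+(HB^2)^{1/5}\right).
\end{equation}
\end{lemma}

\begin{proof}
Call a dyadic interval \emph{covered} if some nonzero rational form of bidegree $(n,m)$ vanishes at all solutions in it. If $1/Z\le|I|<2/Z$, then Lemma \ref{lem:covol} and Minkowski's theorem give a nonzero $\Psi\in\cO_{n,m}$ with $\|\Psi\|_I\ll X^{-\eps}$. Its values at the solutions in $I$ are integers, so they vanish by \eqref{eq:norm}. Thus $I$ is covered. It follows that the maximal covered dyadic intervals partition $[0,2)$ and have length at least $1/Z$. There are at most $2Z$ of them.

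Let $I$ be one of these intervals. By Cramer's rule, the form vanishing at the solutions in $I$ can be chosen with integer coefficients of size at most $X^{O(1)}$. Its $O(1)$ nonconstant irreducible factors over $\Z$ are then admissible. The factors with $m'=0$ account for $O(1)$ solutions, and Lemma \ref{lem:one} applies to those with $m'=1$. Summed over $I$, these contributions are within \eqref{eq:plane}.

Now let $\Phi$ be a factor with $m'\ge2$. If $|I|=1$, which happens at most twice, we use Lemma \ref{lem:high}(1). Otherwise, the dyadic interval $I'\supset I$ of length $2|I|$ is not covered. So $\Phi$ is nonzero at some solution in $I'$, and Lemma \ref{lem:high}(2) applied to $I'$ gives $O(X^\eps Z|I|)$ solutions. The sum of this over $I$ is $O(X^\eps Z)$.
\end{proof}

\subsection{Summation over the planes}

Assume that \eqref{eq:goal} fails for every $\delta>0$. Then there is a sequence of boxes with $X\to\infty$ and
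\begin{equation}\label{eq:bad}
\cN\ge X^{1/3-o(1)}.
\end{equation}
Passing to a subsequence, we may assume that
$$
A=X^{\alpha+o(1)},\qquad BC/A^2=X^{\beta+o(1)},\qquad H=X^{\eta+o(1)},
$$
where $\alpha,\beta,\eta\ge0$ and $6\alpha+3\eta+\beta=1$. By Lemma \ref{lem:elem}, each of
$$
GA^2,\qquad (GB)^{1/2}(G^2A/B)^{1/2},\qquad M
$$
is at least $X^{1/3-o(1)}$. This says that
\begin{equation}\label{eq:region}
0\le\beta\le3\alpha,\qquad 2\beta\le3\eta\le2\beta+3\alpha.
\end{equation}
In particular, $\alpha\ge1/18$ and $\beta\le1/5$. Hence $Q=X^{\nu+o(1)}$ with
$$
\nu=2\alpha+\eta=(1-\beta)/3\ge4/15,
$$
and our assumption $Q\ge X^{1/4}$ holds. The bound $\cN\ll X^\eps GB$ also gives $AC\le B^2X^{o(1)}$. Therefore
$$
(C/B)^3=(BC/A^2)(AC/B^2)^2\le A^3X^{o(1)},
$$
so $C\le ABX^{o(1)}$, and
$$
L_0:=\sqrt M+C=X^{(3\alpha+\beta)/2+o(1)}.
$$

We next choose a plane through each solution $\bx$ in the box. Consider the lattice of integer vectors $\bl$ orthogonal to $\bx$. In the coordinates $(l_1A,l_2B)$ it has determinant $ABc\asymp M$, and on it $L\asymp\max\{|l_1|A,|l_2|B\}$. By Minkowski's second theorem, it contains two independent primitive vectors whose values of $L$ have product $O(M)$. We take the shorter one, unless it is $\pm(b,-a,0)$, in which case we take the other. In both cases $l_3\ne0$ and $L\ll L_0$. If $l_1l_2=0$, then $\bl$ is $\pm(0,c,-b)$ or $\pm(c,0,-a)$, and so $L\ge AC\gg\sqrt A\,L_0$. This is impossible for large $X$. Thus
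\begin{equation}\label{eq:l}
0<|l_1|\ll L_0/A,\qquad0<|l_2|\ll L_0/B,\qquad0<|l_3|\ll L_0/C.
\end{equation}

Suppose first that $l_2=l_3$. Then $l_1a=-l_3(b+c)$ with $\gcd(l_1,l_3)=1$, so
$$
\gcd(a,b+c)=a/|l_3|\gg AC/L_0=X^{o(1)}(AC/B)^{1/2}.
$$
By Lemma \ref{lem:elem}, the number of such solutions is at most
$$
X^{o(1)}GA^{1/6}B^{1/2}C^{1/6}\le X^{1/3-\alpha/6+o(1)}.
$$

For the remaining solutions, we sum \eqref{eq:plane} over the vectors \eqref{eq:l} with $l_2\ne l_3$. There are at most $X^{o(1)}\sqrt M$ such vectors. We shall use the estimate
\begin{equation}\label{eq:rad}
\sum_{0<|l|,|l'|\le X}\frac1{\rad(ll')}\le X^{o(1)},
\end{equation}
which follows from the divisor bound and the convergence of the Euler product for $\sum_{f\ge1}f^{-\eps}/\rad(f)$.

By \eqref{eq:rad}, the terms $B/\rad(l_1l_3)$ add up to at most $X^{o(1)}\sqrt M$. Since $B^2\le BC$, the terms $(HB^2)^{1/5}$ add up to at most $X^{\kappa+o(1)}$, where
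$$
\kappa=\frac{3\alpha+\beta}2+\frac{\eta+2\alpha+\beta}5=\frac13-\frac\alpha{10}-\frac{4\eta}5+\frac{11\beta}{30}\le\frac13-\frac\alpha{10}
$$
by \eqref{eq:region}. So the last two terms in \eqref{eq:plane} contribute at most $X^{1/3-\alpha/10+\eps+o(1)}$.

It remains to sum the term containing $Z$. We split the planes into $O(\log X)$ groups according to the condition $Y\le\sqrt R<2Y$, where $Y$ is a power of $2$. By \eqref{eq:R}, we have $1\le Y\ll L_0/A$. So we may write
$$
Y=X^{(\alpha+\beta)/2-\zeta+o(1)},\qquad 0\le\zeta\le(\alpha+\beta)/2\le2\alpha.
$$
For given $l_2\ne l_3$, a group contains at most $X^{o(1)}Y$ values of $l_1$, because $l_1=l_2+dc_0$ with $d\mid l_2-l_3$ and $c_0\ll Y$. By \eqref{eq:l} and \eqref{eq:rad}, the sum of $1+A/\rad(l_2l_3)$ over the group is therefore at most
$$
X^{o(1)}Y\left(\frac{L_0^2}{BC}+A\right)=X^{1/3-\mu+o(1)},\qquad\text{where}\quad\mu=\frac\alpha2+\eta-\frac\beta6+\zeta.
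$$
For the planes in this group, \eqref{eq:WZ} gives $W=X^{w+2\eps+o(1)}$ with
$$
w=\frac{177\alpha+180\eta-13\beta+46\zeta}{200},
$$
and so $Z=X^{5w^2/(4\nu)+O(\eps)+o(1)}$. We thus save a power of $X$ provided that
\begin{equation}\label{eq:final}
5w^2<4\mu\nu.
\end{equation}

To check \eqref{eq:final}, we may take $\alpha=1$ by homogeneity. The conditions \eqref{eq:region} and $0\le\zeta\le2$ then define a polytope with eight vertices, on which $w,\mu,\nu$ are positive affine functions. Since $2\sqrt{\mu\nu}-\sqrt5\,w$ is concave, it is enough to look at the vertices. In the following table, $5w^2$ is rounded up.
$$
\begin{array}{c|ccc|cc}
(\eta,\beta,\zeta)&w&\mu&\nu&5w^2&4\mu\nu\\ \hline
(0,0,0)&0.885&1/2&2&3.92&4\\
(1,0,0)&1.785&3/2&3&15.94&18\\
(2,3,0)&2.49&2&4&31.01&32\\
(3,3,0)&3.39&3&5&57.47&60\\
(0,0,2)&1.345&5/2&2&9.05&20\\
(1,0,2)&2.245&7/2&3&25.21&42\\
(2,3,2)&2.95&4&4&43.52&64\\
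(3,3,2)&3.85&5&5&74.12&100
\end{array}
$$
So \eqref{eq:final} holds. By compactness, $\mu-5w^2/(4\nu)\ge\delta_0$ for some $\delta_0>0$ which does not depend on $\zeta$ or $\eps$. Collecting all the contributions, we obtain
$$
\cN\le X^{1/3-\min\{\delta_0,\,\alpha/10\}+O(\eps)+o(1)},
$$
where the constant in $O(\eps)$ is absolute. For small $\eps$, this contradicts \eqref{eq:bad}. Hence \eqref{eq:goal} holds, and Theorem \ref{thm:2} is proved.

\end{document}
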